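\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbf H_\C^n}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathfrak C}
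\newcommand{\fm}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}

\title{Lattices of minimal covolume in $\PU(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the cusped complex hyperbolic $n$-orbifolds of smallest volume for $2\le n\le 5$, with no assumption of arithmeticity. The case $n=2$ is a conjecture of Parker. For every $n\ge3$ we also find the lattices of smallest covolume among all arithmetic lattices in $\PU(n,1)$, uniform or not, and count them exactly. This extends the results of Emery and Stover on nonuniform arithmetic lattices, and corrects them for $n\equiv3\pmod 4$.
\end{abstract}

\section{Introduction}

The search for the smallest orbifold modelled on a given symmetric space has two kinds of answer in real hyperbolic geometry. Among arithmetic orbifolds, compact or not, the smallest is known in every dimension (see \cite{Be,BE}). Among all cusped orbifolds it is known up to dimension $9$ \cite{Me,Hi}.

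Less is known for complex hyperbolic space $\Hy$. Parker \cite{Pa} proved that a cusped $2$-orbifold has volume at least $1/4$. He singled out two examples, of volume $\pi^2/27$, and conjectured that they are the smallest. Stover confirmed this among arithmetic orbifolds \cite{St1}, and later found the smallest arithmetic $2$-orbifold, which is compact \cite{St2}. Emery and Stover \cite{ES} treated all dimensions, for lattices that are both arithmetic and nonuniform. Here we remove the first hypothesis for $n\le5$ and the second for all $n\ge3$.

Throughout, $n\ge2$ and $N=n+1$. When $N$ is even we write $N=2m$. The holomorphic sectional curvature is $-1$, so covolume and Euler--Poincar\'e characteristic are related by $\vol(\Hy/\Gamma)=(4\pi)^n|\chi(\Gamma)|/N!$. For an imaginary quadratic field $\ell$ with $L$-function $L_\ell=\zeta_\ell/\zeta$, put
\[
\cM_\ell=2^{-n}\prod_{\substack{2\le j\le N\\ j\text{ even}}}|\zeta(1-j)|\prod_{\substack{3\le j\le N\\ j\text{ odd}}}|L_\ell(1-j)|.
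\]
With $\ell_0=\Q(\sqrt{-3})$, define
\[
\nu(n)=\begin{cases}
N\cM_{\ell_0}& n\text{ even},\\
2N\cM_{\ell_0}& n\equiv1\pmod4,\\
N(3^m-1)\cM_{\ell_0}& n\equiv3\pmod4,\ n\ge7,\\
1/1920& n=3.
\end{cases}
\]

\begin{thm}\label{A}
Let $2\le n\le5$, and let $\Gamma<\PU(n,1)$ be any nonuniform lattice. Then $|\chi(\Gamma)|\ge\nu(n)$. The lattices attaining this bound are arithmetic, and are counted up to isomorphism in the following table.
\[
\begin{array}{c|cccc}
n&2&3&4&5\\\hline
\nu(n)&1/72&1/1920&1/31104&1/6531840\\
\text{covolume}&\pi^2/27&\pi^3/720&\pi^4/14580&\pi^5/4592700\\
\text{number}&2&1&2&1
\end{array}
\]
In particular, Parker's conjecture holds.
\end{thm}

\begin{thm}\label{B}
Let $\Gamma<\PU(n,1)$ be an arithmetic lattice, assumed nonuniform if $n=2$. Then $|\chi(\Gamma)|\ge\nu(n)$. Up to conjugacy, and also up to isomorphism, equality holds for exactly two lattices if $n$ is even and exactly one if $n$ is odd. These lattices are nonuniform. They are associated with $\Q(i)$ if $n=3$ and with $\Q(\sqrt{-3})$ otherwise.
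\end{thm}

The exception for $n=2$ is necessary, since the arithmetic minimum there is $1/288$ \cite{St2}.

\begin{cor}\label{cor}
The minimal lattice in $\PU(9,1)$ is the unique lattice of smallest $|\chi|$, and of smallest covolume, among all arithmetic lattices in all the groups $\PU(n,1)$, $n\ge2$.
\end{cor}

For a fixed field $\ell$, the multiplicity of the minimum, and for odd $n$ the minimum itself, are determined in \cite{ES} only within bounds. We obtain exact values. Let $\cC_\ell$ be the class group, $h_{\ell,j}=|\cC_\ell/\cC_\ell^j|$, and $r_\ell$ the number of ramified primes. Let $\nu_\ell(n)$ be the least $|\chi|$ of a nonuniform arithmetic lattice associated with $\ell$.

\begin{thm}\label{C}
\begin{enumerate}
\item If $n$ is even, then $\nu_\ell(n)=N\cM_\ell/h_{\ell,N}$, as in \cite{ES}. It is attained by $2^{r_\ell}h_{\ell,N}$ conjugacy classes, forming $2^{r_\ell-1}(h_{\ell,N}+1)$ isomorphism classes.
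\item If $n\equiv1\pmod4$, then $\nu_\ell(n)=2N\cM_\ell/h_{\ell,m}$. It is attained by $h_{\ell,m}$ conjugacy classes, forming $(h_{\ell,m}+1)/2$ isomorphism classes.
\item Let $n\equiv3\pmod4$. For an inert prime $p$ put $t_p=(p^N-1)/(p+1)$ and $c_p=h_{\ell,m}$. For a ramified prime $p=\mathfrak p^2$ put $t_p=(p^m-1)/2$ and $c_p=|\cC_\ell/\langle\cC_\ell^m,\mathfrak p\rangle|$. Then $\nu_\ell(n)=2N\cM_\ell\min_p t_p/c_p$. It is attained by $\sum c_p$ conjugacy classes, the sum being over the minimizing primes.
\end{enumerate}
\end{thm}

\begin{rmk}
For $n\equiv3\pmod4$ these statements disagree with \cite[Thms.~1.3, 1.4]{ES}. The computation there uses a group that is quasi-split at every prime, and Hilbert reciprocity excludes such a group in these dimensions (\S\ref{groups}). As a check on the case $n=3$, consider the Deligne--Mostow lattice with weights $(1,1,1,1,1,3)/4$, which is associated with $\Q(i)$. McMullen's formula \cite{Mc} gives it Euler characteristic $(-6+10-\frac{35}8+\frac5{16})/5!=-1/1920$. It is therefore the minimal lattice in $\PU(3,1)$.
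\end{rmk}

The arithmetic part of the proof, in \S\S\ref{arith}--\ref{fields}, follows \cite{ES} in combining Prasad's formula \cite{Pr} with the cohomological methods of Borel and Prasad \cite{BP}. We compute the index of a principal lattice in its normalizer exactly, over any totally real field.

The geometric part, in \S\S\ref{cusps}--\ref{final}, shows that a nonuniform lattice of small covolume is arithmetic. Its starting point is Parker's use of vertical translations to measure a cusp \cite{Pa}. We add a packing estimate and a study of the largest horoballs, in the manner of Meyerhoff \cite{Me} and Adams \cite{Ad}. A height reduction argument of the kind used in \cite{Al,FP} then gives arithmeticity. We have not been able to extend Theorem~\ref{A} to $n\ge6$, where our packing estimate leaves too many possible cusps. Uniform nonarithmetic lattices are not treated.

\section{Covolumes of maximal arithmetic lattices}\label{arith}

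\subsection{The algebraic groups}\label{groups}

An arithmetic lattice in $\PU(n,1)$ comes from a totally real field $k$ of degree $d$, a totally imaginary quadratic extension $\ell/k$, and a $k$-group $G=\SU(B,\sigma)$. Here $B$ is a central simple $\ell$-algebra of degree $N$ with an involution of the second kind. The group $G$ is $\SU(n,1)$ at one real place and compact at the others. The lattice is nonuniform exactly when $k=\Q$ and $B$ is a matrix algebra.

Let $T$ be the set of finite places at which $G$ is not quasi-split. If $B$ is not a matrix algebra, then $T$ contains a place that splits in $\ell$. Otherwise $G=\SU(h)$ for a hermitian form $h$, and $T=\emptyset$ for odd $N$. For $N=2m$, the set $T$ consists of the finite places where $(-1)^m\det h$ is not a local norm. The product of the signs of this element at the real places is $(-1)^{md+1}$, so Hilbert reciprocity gives
\begin{equation}\label{parity}
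\#T\equiv md+1\pmod2 .
\end{equation}
For $k=\Q$, each finite set of nonsplit primes satisfying \eqref{parity} comes from exactly one group $\SU(h)$, by Landherr's classification.

Let $C$ be the center of $G$ and $\bar G=G/C$. For a coherent collection $P=(P_v)$ of parahoric subgroups, put $\Lambda_P=G(k)\cap\prod P_v$, and let $\Gamma_P$ be the stabilizer of $P$ in $\bar G(k)$. Every arithmetic lattice lies in some $\Gamma_P$ \cite[Prop.~1.4]{BP}.

\subsection{An exact formula}

Put $\varepsilon=\gcd(2,N)$. Let $\Omega_v=\Z/N$ if $v$ splits in $\ell$, and $\Omega_v=\Z/\varepsilon$ otherwise. The Kottwitz homomorphism \cite[\S7]{Ko} is a surjection
\[
\kappa_v:H^1(k_v,C)=\bar G(k_v)/\mathrm{im}\,G(k_v)\to\Omega_v,
\]
through which $\bar G(k_v)$ acts on the types of parahorics. Let $\Omega_v(P)$ be the stabilizer of the type of $P_v$. The groups $\bar G(k_v)$, $v\mid\infty$, are connected. By the Hasse principle, the image of $\bar G(k)$ in $H^1(k,C)$ is therefore the subgroup $A$ of classes trivial at the real places. Define
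\[
\CC=\coker\Big(A\to\bigoplus_v\Omega_v\Big),\qquad \CC_P=\CC\big/\mathrm{im}\bigoplus_v\Omega_v(P).
\]

Let $Z_j=\zeta_k$ and $\ff_j=D_k$ for even $j$. Let $Z_j=L_{\ell/k}$ and $\ff_j=\ff:=D_\ell/D_k$ for odd $j$. Here $D$ denotes the absolute discriminant. Put
\begin{equation}\label{mj}
\fm_j=2^{-d}|Z_j(1-j)|=\Big(\frac{(j-1)!}{(2\pi)^j}\Big)^d\ff_j^{\,j-1/2}Z_j(j),\qquad \cM=\prod_{j=2}^N\fm_j .
\end{equation}
Prasad's formula \cite[Thm.~3.7]{Pr}, normalized as in \cite[\S4]{BP}, reads $|\chi(\Lambda_P)|=N\cM\prod_ve_v$. The factor $e_v$ is a ratio of orders of finite reductive groups, with the powers of the residue characteristic removed. Its numerator comes from the reductive quotient of a parahoric of maximal volume in the quasi-split inner form, and its denominator from that of $P_v$. We set $f_v=e_v/|\Omega_v(P)|$.

Finally let $\cC'=\cC_\ell/\mathrm{im}\,\cC_k$ and $h'=|\cC'|$, and let $\cC_k^+$ be the narrow class group of $k$.

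\begin{prop}\label{formula}
We have
\[
|\chi(\Gamma_P)|=\frac{\varepsilon N\cM}{|\CC_P|}\prod_vf_v .
\]
For odd $N$, $\CC\cong\cC'/\cC'^N$. For even $N$, $\CC$ is the cokernel of the map $\cC_\ell\to\cC_k^+\times\cC'$ given by $\mathfrak a\mapsto(\mathrm N_{\ell/k}\mathfrak a,\mathfrak a^m)$. In both cases $|\CC|\le\varepsilon h'$.
\end{prop}

\begin{proof}
Let $A_0=\ker(A\to\bigoplus\Omega_v)$. The image $\bar\Lambda_P$ of $\Lambda_P$ in $\bar G(k)$ is $\Lambda_P/\mu_N(\ell)$. By \cite[Prop.~2.9]{BP}, $\Gamma_P/\bar\Lambda_P$ is the group of $a\in A$ with $\kappa_v(a)\in\Omega_v(P)$ for all $v$. Its order is $|A_0|\,|\CC_P|\,|\CC|^{-1}\prod|\Omega_v(P)|$. So the formula amounts to
\begin{equation}\label{index}
\frac{|A_0|}{|\CC|\,|\mu_N(\ell)|}=\frac1\varepsilon .
\end{equation}

Let $\mathbf T=\Res_{\ell/k}\mathbf G_m/\mathbf G_m$ and $J=\mathbf T(k)=\ell^\times/k^\times$. Let $I=I_\ell/I_k$ be the quotient of the groups of fractional ideals. For odd $N$, the group $C$ is the kernel of the $N$th power map on $\mathbf T$. For even $N$, it is the kernel of the map $z\mapsto(z\bar z,z^m)$ from the center $\Res_{\ell/k}\mathbf G_m$ of $\mathrm{GU}(B,\sigma)$ to $\mathrm{GU}(B,\sigma)/G\cong\mathbf G_m\times\mathbf T$. The Kottwitz maps of these tori are the divisor maps. In the two cases we thus get commutative squares
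\[
\begin{array}{ccc}J&\longrightarrow&J\\ \downarrow\scriptstyle\alpha&&\downarrow\scriptstyle\beta\\ I&\longrightarrow&I\end{array}
\qquad\qquad
\begin{array}{ccc}\ell^\times&\longrightarrow&k^\times_{+}\times J\\ \downarrow\scriptstyle\alpha&&\downarrow\scriptstyle\beta\\ I_\ell&\longrightarrow&I_k\times I\end{array}
\]
where the subscript $+$ means totally positive. In each square the top row has kernel $\mu_N(\ell)$ and cokernel $A$. The bottom row is injective, with cokernel $\bigoplus\Omega_v$. Hence $\CC=\coker(\coker\alpha\to\coker\beta)$, as claimed. Class field theory gives $[\cC_k^+:\mathrm N\cC_\ell]\le2$, whence the bound on $|\CC|$.

Compute the Euler characteristic of a square by rows and by columns. This shows that the left side of \eqref{index} is $\iota\,|\coker\alpha|/|\coker\beta|$, where $\iota$ is the ratio $|\coker|/|\ker|$ for the map $\ker\alpha\to\ker\beta$. For odd $N$, the map $\alpha=\beta$ has finite kernel, and we get $1$.

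For even $N$, write $E_k,E_\ell$ for the unit groups, $J_0=\ker(J\to I)$ and $\kappa=|\ker(\cC_k\to\cC_\ell)|$. Then $|J_0|=\kappa[E_\ell:E_k]$. The map $E_\ell\to E_k^+\times J_0$ restricts to $u\mapsto(u^2,1)$ on $E_k$, so $\iota=\kappa[E_k^+:E_k^2]/2$. Also $|\coker\alpha|=h_\ell$ and $|\coker\beta|=|\cC_k^+|\,h'=[E_k^+:E_k^2]\,\kappa h_\ell$. This gives $1/2$.
\end{proof}

\subsection{Local factors}

Let $q$ be the order of the residue field at $v$.

\begin{lem}\label{local}
We always have $f_v\ge1$.
\begin{enumerate}
\item Let $v\notin T$. Then $f_v=1$ exactly when $P_v$ is hyperspecial ($v$ unramified) or special ($v$ ramified). In that case $\Omega_v(P)=1$.
\item Let $v\in T$ and $N\ge4$. Then $f_v>1$. If $N=2m$, then $f_v\ge(q^m-1)/2$, with equality only at ramified $v$ and for exactly one type.
\item If $v\in T$ is ramified, then $\Omega_v(P)=\Omega_v$. If $v\in T$ is inert, the least value of $f_v$ is $(q^N-1)/(q+1)$. It is attained by two types, which $\Omega_v$ exchanges.
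\end{enumerate}
\end{lem}

\begin{proof}
The reductive quotients are read from the tables of \cite{Ti}. Square brackets denote Gaussian binomial coefficients.

Let $v$ be split, so $G(k_v)=\SL_{N/e}(D)$ with $D$ a division algebra of degree $e$. We have $|\Omega_v(P)|\le N$. If $e=1$ and $P_v$ is not hyperspecial, then $e_v\ge(q^N-1)/(q-1)>N$. If $e>1$, then $e_v\ge\prod_{j\le N,\,e\nmid j}(q^j-1)\ge q^{N-1}-1$. This is at least $N$, and exceeds $N$ for $N\ge4$. For $N=2m$ it exceeds $m(q^m-1)$.

Let $v$ be nonsplit. A nonmaximal parahoric has index at least $q+1>|\Omega_v|$ in a maximal one, so it has strictly larger $f_v$. It remains to treat maximal parahorics.

For inert $v$ the quotient is $\mathrm S(\U_j\times\U_{N-j})$, and $e_v=\big|{N\brack j}_{-q}\big|$. This is nondecreasing for $0\le j\le N/2$, and is at least $3$ unless $j\in\{0,N\}$. For even $N$, the group $\Omega_v$ exchanges $j$ and $N-j$, and $j$ is odd exactly when $v\in T$. The value at $j=1$ is then $(q^N-1)/(q+1)$. For $N\ge6$ the value at $j=2$ is more than twice this.

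For ramified $v$ and $N=2u+1$, the quotient is $\Sp_{2j}\times\SO_{2(u-j)+1}$ and $e_v={u\brack j}_{q^2}$. For ramified $v$ and $N=2m$, there are two special vertices with quotient $\Sp_N$ if $v\notin T$, and $\Omega_v$ exchanges them. All other vertices are fixed by $\Omega_v$. They have quotient $\Sp_{2j}\times\SO^\pm_{2(m-j)}$ with $j<m$, the sign being $-$ exactly when $v\in T$. For these, $e_v={m\brack j}_{q^2}(q^{m-j}\pm1)$, which is smallest only at $j=0$.
\end{proof}

\subsection{The proof of Theorem~\ref{C}}

Let $k=\Q$ and $G=\SU(h)$. Then $\CC=\cC_\ell/\cC_\ell^N$ for odd $N$ and $\CC=\cC_\ell/\cC_\ell^m$ for even $N$. In the latter case, at a ramified prime $p=\mathfrak p^2$, the image of $\Omega_p$ is generated by $\mathfrak p$.

If $4\nmid N$, then $T=\emptyset$ is allowed. By Proposition~\ref{formula} and Lemma~\ref{local}, the minimum is attained exactly when all $f_v=1$. If $4\mid N$, then $T$ contains a prime $p$ by \eqref{parity}, and $|\chi(\Gamma_P)|\ge2N\cM_\ell t_p/c_p$. Equality holds exactly when $T=\{p\}$ and every $f_v$ is minimal. This gives the values of $\nu_\ell(n)$.

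We count as in \cite[\S4]{ES}. The preimage of $\Gamma_P$ in $G(\Q)$ is $\Lambda_P$, which determines $P$ by strong approximation. So conjugacy classes of minimal lattices correspond to $\bar G(\Q)$-orbits of minimizing collections. Again by strong approximation, the $\bar G(\Q)$-orbits in the adelic orbit of $P$ form a torsor under $\CC_P$. For odd $N$ there are $2^{r_\ell}$ adelic orbits, since each ramified prime has two inequivalent special types. For even $N$, each minimizing $T$ gives one adelic orbit.

By Mostow--Prasad rigidity, isomorphism classes are the orbits of complex conjugation on conjugacy classes. Taking $h$ diagonal, complex conjugation is a $\Q$-automorphism of $G$ that inverts $C$. It preserves each of our adelic orbits and acts on the torsor by a map $c\mapsto c_0c^{-1}$. If $4\nmid N$, then $|\CC|$ is odd, so this map has exactly one fixed point. \qed

\section{Comparing the fields}\label{fields}

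Let $w_\ell$ be the number of roots of unity in $\ell$, and let $\Delta=D_\ell/D_k^2$.

\begin{lem}\label{class}
We have $h'\le2w_\ell\,\ff\,(4\pi)^{-d}\zeta_k(2)$.
\end{lem}

\begin{proof}
The map $y\mapsto y/\bar y$ embeds $J_0$ in the roots of unity of $\ell$, so $\kappa[E_\ell:E_k]\le w_\ell$. By the class number formula,
\[
h'=\kappa h_\ell/h_k=2^{1-d}\kappa[E_\ell:E_k]L_{\ell/k}(0)\le2^{1-d}w_\ell L_{\ell/k}(0).
\]
The completed function $\xi(s)=\ff^{s/2}\big(\pi^{-(s+1)/2}\Gamma(\frac{s+1}2)\big)^dL_{\ell/k}(s)$ increases for $s\ge1$, by its Hadamard product. Hence $L_{\ell/k}(0)=\xi(1)\le\xi(2)\le\ff(2\pi)^{-d}\zeta_k(2)$.
\end{proof}

A superscript $0$ will refer to $\ell_0/\Q$. For $j=2,\dots,6$ the numbers $\fm^0_j$ are $\frac1{24},\frac19,\frac1{240},\frac13,\frac1{504}$. Put $Q_N=\cM/(h'\cM^0)$, and write $\nu(n)=\varepsilon N\cM^0\tau_N$. Thus $\tau_4=27/8$, $\tau_N=(3^m-1)/2$ for the other multiples of $4$, and $\tau_N=1$ otherwise. Proposition~\ref{formula} gives
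\begin{equation}\label{compare}
\frac{|\chi(\Gamma_P)|}{\nu(n)}\ge\frac{Q_N\prod f_v}{\varepsilon\tau_N},
\end{equation}
and the factor $\varepsilon$ can be omitted when $k=\Q$. If $N=4$, or if $k=\Q$ and $4\mid N$, then $T\ne\emptyset$ by \S\ref{groups}. We use the bounds $L_{\ell/k}(j)\ge\zeta(j)^{-d}$ and $L_{\ell_0}(j)<1$.

\subsection{Imaginary quadratic fields}

Let $k=\Q$ and $\ell\neq\ell_0$. For $\ell=\Q(i)$ we have $Q_3=Q_4=9/4$. For $D_\ell=7$ we have $h'=1$ and $Q_3=Q_4>6$. For $D_\ell\ge8$, Lemma~\ref{class} gives
\[
Q_3=Q_4\ge\frac{2}{\pi\zeta(3)}(D_\ell/3)^{3/2}>9/4 .
\]
Each odd $j\ge5$ contributes a further factor of at least $(4/3)^{9/2}/\zeta(5)>9/4$. So $Q_N\ge(9/4)^{\lfloor n/2\rfloor}$, and $|\chi|>\nu(n)$ if $4\nmid N$. If $4\mid N$, then $Q_N\prod f_v\ge(9/4)^{m-1}(2^m-1)/2$. This exceeds $\tau_N$ for $m\ge4$. For $m=2$ it equals $\tau_4$, and equality holds throughout only for $\ell=\Q(i)$ and $T=\{2\}$.

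Now let $\ell=\ell_0$. If $4\nmid N$, then $|\chi|\ge\nu(n)$, and equality forces $T=\emptyset$. (For $N=3$ we have assumed this.) Suppose $4\mid N$. The prime $2$ is inert and $(4^m-1)/3>(3^m-1)/2$. So Lemma~\ref{local} gives $\prod f_v\ge(3^m-1)/2$, with equality only for $T=\{3\}$. This bound is $\tau_N$ for $N\ge8$, and is $4>\tau_4$ for $N=4$.

In every case of equality, $B$ is a matrix algebra and $h_\ell=r_\ell=1$. Theorem~\ref{C} then gives the numbers of lattices asserted in Theorem~\ref{B}.

\subsection{Fields of higher degree}

Let $d\ge2$ and $N\ge4$. We show that $|\chi(\Gamma_P)|>\nu(n)$.

Comparing Euler factors gives $L_{\ell/k}(3)\zeta_k(4)\ge(\zeta(4)\zeta(6)/\zeta(3))^d>0.915^d$. Also $0.915\cdot48\pi/(2\pi)^9>9\cdot10^{-6}$. From \eqref{mj} and Lemma~\ref{class} we obtain
\begin{equation}\label{Q4}
Q_4\ge\frac{25920}{w_\ell}\,(9\cdot10^{-6})^d\,D_k^{13/2}\Delta^{3/2}.
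\end{equation}
We use the following standard facts (see \cite{Od,PY}). Totally real cubic fields have discriminant $49$ or at least $81$. Totally real quartic fields have discriminant at least $725$. For $d\ge5$ we have $D_k^{1/d}>6.5$. The only totally imaginary quartic fields with discriminant below $144$ are one of discriminant $117$ and $\Q(\zeta_5)$. The cubic field of discriminant $49$ has narrow class number one, and its primes have norm at least $7$. Since $\Delta$ is the norm of an ideal of $k$, \eqref{Q4} gives the following bounds.
\[
\begin{array}{l|l|c}
\text{fields}&\text{input}&Q_4>\\\hline
d\ge5&w_\ell\le8d^2&100\\
d=4&w_\ell\le30&22\\
d=3,\ D_k\ge81&w_\ell\le6,\text{ or }(w_\ell,\Delta)=(18,3)&7.9\\
D_k=49&w_\ell\le14,\ \Delta\ge7&2.4\\
d=2,\ D_k\ge13&w_\ell\le6&6\\
D_k=12&w_\ell=2&10\\
D_k=8&w_\ell=2,\ \Delta\ge4,\text{ or }(w_\ell,\Delta)=(6,9)&6\\
D_k=5&w_\ell=2,\ \Delta\ge9,\text{ or }(w_\ell,\Delta)=(4,16)&0.98
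\end{array}
\]
This leaves out four fields. They have class number one, and we compute $Q_4$ exactly.
\[
\begin{array}{l|cccc}
\ell&\zeta_k(-1)&|L_{\ell/k}(-2)|&\zeta_k(-3)&Q_4\\\hline
\Q(\zeta_5)&1/30&4/5&1/60&9/25\\
\Q(\sqrt5,\sqrt{-3})&1/30&32/9&1/60&8/5\\
\Q(\zeta_8)&1/12&3/2&11/120&297/32\\
\Q(\zeta_{12})&1/6&1/9&23/60&23/4
\end{array}
\]

Let $N=4$. By \eqref{compare} it suffices that $Q_4\prod f_v>27/4$. Lemma~\ref{local} gives $\prod f_v\ge3/2$ in general, $\prod f_v\ge15/2$ for $D_k=5$, and $\prod f_v\ge24$ for $D_k=49$. This settles every field except $\Q(\zeta_5)$. For that field $\CC=1$ and the place with $q=4$ is inert. So $\prod f_v\ge12$ and $|\chi|\ge8\cdot12/144000=1/1500>\nu(3)$.

Let $N\ge5$. The data above give $\ff^{1/d}\ge\sqrt{12}$, and $\ff\ge25$ if $D_k=5$. Then \eqref{mj} gives $\fm_5>0.4$ in all cases, and $\fm_5>10$ if $D_k=5$. Hence $Q_5>1$. In the same way, \eqref{mj} gives $\fm_j/\fm_j^0>13$ for $j=6,7$. For $j\ge6$ this estimate only improves when $j$ is replaced by $j+2$, because $j(j+1)>4\pi^2$. So $Q_N>13^{N-5}\ge\varepsilon\tau_N$. This completes the proof of Theorem~\ref{B}. \qed

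\begin{proof}[Proof of Corollary~\ref{cor}]
The expression $\varepsilon N\cM_{\ell_0}$ has its unique minimum at $n=9$, and so does the corresponding volume. This is the numerical computation of \cite[\S5]{ES}. The expression is at most $\nu(n)$, with equality at $n=9$. Now apply Theorem~\ref{B}, together with the bound $\chi\ge1/288$ of \cite{St2} for $n=2$.
\end{proof}

\section{Cusps and horoballs}\label{cusps}

From now on $\Gamma<\PU(n,1)$ is an arbitrary nonuniform lattice. We put $r=n-1$ and $\omega=e^{2\pi i/3}$.

\subsection{Invariants of a cusp}

Let $V=\C^r$, and give $\C\oplus V\oplus\C$ the form
\[
\langle(\alpha,z,\beta),(\alpha',z',\beta')\rangle=\langle z,z'\rangle+\alpha\bar\beta'+\beta\bar\alpha' .
\]
The vector $e_\infty=(1,0,0)$ represents a boundary point $\infty$. The other boundary points form the Heisenberg group $H=V\times\R$, with product $(\tau,t)(z,s)=(\tau+z,t+s+\im\langle\tau,z\rangle)$. The point $x=(z,s)$ is represented by $\hat x=(-\frac12|z|^2+is,z,1)$, and $(\tau,t)$ acts by
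\begin{equation}\label{transl}
(\alpha,z,\beta)\mapsto\big(\alpha-\langle z,\tau\rangle+(-\tfrac12|\tau|^2+it)\beta,\ z+\beta\tau,\ \beta\big).
\end{equation}
Put
\[
w(x,x')=-\langle\hat x,\hat x'\rangle=\tfrac12|z-z'|^2-i(s-s'+\im\langle z,z'\rangle),\qquad\rho=|w| .
\]
Then $\sqrt\rho$ is a left invariant metric on $H$, the Cygan metric. The points of $\Hy$ are the vectors $\hat x-ye_\infty$ with $y>0$, and the volume form is $2^ry^{-n-1}dz\,ds\,dy$. See \cite{Go,Pa}.

Place a cusp of $\Gamma$ at $\infty$, with stabilizer $\Gamma_\infty<H\rtimes\U(V)$. The group $\Gamma_H=\Gamma\cap H$ is a lattice in $H$. Its projection to $V$ is a lattice $\Lambda$, preserved by the finite group $F=\Gamma_\infty/\Gamma_H<\U(V)$. After a dilation, the center of $\Gamma_H$ is generated by $(0,1)$. Taking commutators shows that $E=2\im\langle\,,\rangle$ is integral on $\Lambda$. Its Pfaffian $\Pf=2^r\vol(V/\Lambda)$ is therefore a positive integer. We write $a$ for the minimum of $|\tau|^2$ on $\Lambda\smallsetminus\{0\}$.

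Let $\mathcal V$ be the orbit of $e_\infty$ under the preimage of $\Gamma$ in $\U(n,1)$. For $v\in\mathcal V$, the group $\Gamma$ contains the transvection $X\mapsto X+i\langle X,v\rangle v$. Let $v,v'\in\mathcal V$ be nonproportional, and put $c=|\langle v,v'\rangle|$. On their span the two transvections are conjugate to $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-c&1\end{smallmatrix}\right)$, and on its orthogonal complement they are trivial. Hecke's discreteness criterion \cite{He} gives
\[
c\in\Sigma=\{2\cos(\pi/j):j\ge3\}\cup[2,\infty).
\]
The first values of $c^2$ are $1$, $2$, $2.618\ldots$, $3$, $3.246\ldots$.

Each $x\in\Gamma\infty\smallsetminus\{\infty\}$ has a \emph{weight} $\lambda_x>0$, defined by $\lambda_x\hat x\in\mathcal V$. Distinct points satisfy $\lambda_x\lambda_{x'}\rho(x,x')\ge1$, so only finitely many $\Gamma_H$-orbits have weight below a given bound. Let $\lambda$ be the least weight, and call $x$ \emph{full} if $\lambda_x=\lambda$. Then $\lambda\in\Sigma$, and
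\begin{equation}\label{sep}
\lambda_x\lambda_{x'}\rho(x,x')\in\Sigma\cap[\lambda,\infty)\qquad(x\ne x').
\end{equation}

For $x=(z,s)$ and $(\tau,t)\in\Gamma_H$, put $\sigma_x(\tau)=t+E(\tau,z)\in\R/\Z$. Let $\|\cdot\|$ denote the distance to $\Z$. The translates of $x$ lying over $z+\tau$ have $\rho^2=\frac14|\tau|^4+(\sigma_x(\tau)+j)^2$ with $j\in\Z$. So for full $x$ and $\tau\neq0$,
\begin{equation}\label{twist}
\lambda^2\big(\tfrac14|\tau|^4+\|\sigma_x(\tau)\|^2\big)\ge1,\qquad\text{and hence}\qquad a^2\ge4\lambda^{-2}-1 .
\end{equation}
The group law gives
\begin{equation}\label{triple}
\sigma_x(\tau_1)+\sigma_x(\tau_2)+\sigma_x(\tau_3)\equiv\tfrac12E(\tau_1,\tau_2)\quad\text{if }\tau_1+\tau_2+\tau_3=0 .
\end{equation}

\begin{lem}\label{small}
\begin{enumerate}
\item If $\Z[\omega]\tau\subset\Lambda$ and $|\tau|^2=2/\sqrt3$, then $\lambda^2>2.618$.
\item If $\lambda=1$, then $a\ne4/\sqrt3$. If moreover $a=2$, then $\sigma_x$ vanishes on minimal vectors for every full $x$.
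\end{enumerate}
\end{lem}

\begin{proof}
In (1), $E(\omega\tau,\tau)=2$. By \eqref{triple}, $\|\sigma_x\|\le1/3$ on one of $\tau,\omega\tau,\omega^2\tau$. So $\lambda^2\ge9/4$, and we use $\lambda\in\Sigma$. In (2), the number $a^2/4+\|\sigma_x(\tau)\|^2$ cannot lie strictly between $1$ and $2$, by \eqref{sep}.
\end{proof}

\subsection{A lower bound for the volume}

\begin{prop}\label{volume}
With $\beta_2=1$, $\beta_3=1.48$, $\beta_4=1.87$ and $\beta_5=2.33$, we have
\[
\vol(\Hy/\Gamma)\ge\beta_n\frac{\lambda^n\Pf}{n|F|}\qquad(2\le n\le5).
\]
\end{prop}

\begin{proof}
An element of $\Gamma$ taking $x'$ to $\infty$ takes the point $(x,y)$ to a point of height
\begin{equation}\label{height}
y\big/\big(\lambda_{x'}^2|y+w(x,x')|^2\big).
\end{equation}
Let $\mathcal F$ be the set where $\lambda_{x'}|y+w(x,x')|>1$ for all $x'$. Then $\mathcal F/\Gamma_\infty$ embeds in $\Hy/\Gamma$. The set $\mathcal F$ contains the horoball $y>1/\lambda$, whose quotient has volume $\lambda^n\Pf/(n|F|)$. This proves the case $n=2$.

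For $n\ge3$, dilate so that this horoball is $y>1$, and put $b_x=\lambda/\lambda_x\le1$. Now $\mathcal F$ is the complement of the caps $|y+w(\cdot,x)|\le b_x$, and $\rho(x,x')\ge b_xb_{x'}$. Since $\sqrt{bb'}\ge\sqrt b+\sqrt{b'}-1$, the open Cygan balls of radius $\sqrt{b_x}-\frac12$ about the points $x$ are disjoint.

In the coordinate $w=\xi+i\eta$, Haar measure on $H$ is proportional to $\xi^{n-2}d\xi\,d\eta$. The ball just described has measure
\[
(\sqrt b-\tfrac12)^{2n}I_n,\qquad I_n=2\int_0^1\xi^{n-2}\sqrt{1-\xi^2}\,d\xi .
\]
For $5/6\le y\le b$, the slice of the corresponding cap at height $y$ has measure
\[
2\int_0^{b-y}\xi^{n-2}\sqrt{b^2-(y+\xi)^2}\,d\xi\le2\sqrt2\,\mathrm B(n-1,\tfrac32)(b-y)^{n-1/2}.
\]
The quotient $(b-y)^{n-1/2}/(\sqrt b-\frac12)^{2n}$ increases with $b\in[y,1]$. Indeed, its logarithmic derivative is at least $6(n-\frac12)-3n$. So the caps cover at most a fraction $C_n(1-y)^{n-1/2}$ of the level $y$, where $C_n=2\sqrt2\,4^n\mathrm B(n-1,\frac32)/I_n$. Explicitly, $C_3<72.5$, $C_4<281$ and $C_5<1104$.

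Including the levels $5/6\le y\le1$ therefore multiplies the volume by at least
\[
1+n\int_0^{1/6}\frac{1-C_nt^{n-1/2}}{(1-t)^{n+1}}\,dt\ge\Big(\frac65\Big)^n-\frac{n}{n+\frac12}\Big(\frac65\Big)^{n+1}\frac{C_n}{6^{n+1/2}} .
\]
The right side exceeds $1.484$, $1.877$ and $2.330$ for $n=3,4,5$.
\end{proof}

\subsection{A criterion for arithmeticity}

When $\Lambda$ is similar to a root lattice, we call its minimal vectors roots. By $A_2^r$ we always mean a sum of hexagonal lattices lying in orthogonal complex lines.

\begin{prop}\label{criterion}
The lattice $\Gamma$ is arithmetic in each of the following cases.
\[
\begin{array}{c|c|c|l}
&\lambda^2&a&\Lambda\text{ similar to}\\\hline
\mathrm{(i)}&1&\sqrt3&A_2,\ D_4,\ E_6\text{ or }E_8\\
\mathrm{(ii)}&2&1&D_4\text{ or }E_8\\
\mathrm{(iii)}&3&1/\sqrt3&A_2^r,\ r\le3\\
\mathrm{(iv)}&1&2&D_4
\end{array}
\]
\end{prop}

\begin{proof}
Move a full point to $0\in H$. By \eqref{twist} and Lemma~\ref{small}, every $(\tau,t)\in\Gamma_H$ with $\tau$ a root has $t\equiv t_0$, where $t_0=\frac12$ in (i)--(iii) and $t_0=0$ in (iv). Put $\theta=(t_0+\frac i2a)^{-1}$, so $|\theta|=\lambda$. Let $\cO=\Z[\omega]$ in (i) and (iii), and $\cO=\Z[i]$ in (ii) and (iv). In each case $\theta\in\cO$, $\bar\theta\cO=\theta\cO$ and $\Z+\Z\theta^{-1}=\theta^{-1}\cO$.

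\emph{Step 1: each point of $H$ has $\rho<1/\lambda$ from some point of $\Gamma_H0$.} If $R$ is the covering radius of $\Lambda$, we can always achieve $\rho^2\le(R^4+1)/4$. By \cite[Ch.~4]{CS}, $R^2/a$ equals $r/3,\frac12,\frac23,\frac12$ for $A_2^r,D_4,E_6,E_8$. This proves the claim, except over the deep holes $z$ of $A_2^3$, where we only get $\rho\le1/\lambda$. Such a $z$ may be assumed to have $0$ and a root $\tau$ among its nearest lattice points. Then $\im\langle z,\tau\rangle=\pm\frac16$. The values of $\im w$ relative to $0$ and to $(\tau,\frac12)$ thus differ by $\frac12\pm\frac16$. They are not both congruent to $\frac12$, so the inequality is strict here too.

By \eqref{sep}, it follows that every full point lies in $\Gamma_H0$.

\emph{Step 2: a sublattice.} Choose $g\in\Gamma$ with $g0=\infty$, and let $\Gamma'=\langle\Gamma_H,g\rangle$. By Step 1, compactness and \eqref{height}, there is $y_0>0$ such that $\Gamma'$ can raise any point of height below $y_0$. The height attains a maximum on each orbit, since only finitely many of the values \eqref{height} exceed $y$. So every $\Gamma'$-orbit meets $\{y\ge y_0\}$. Hence $\Gamma'$ has finite covolume.

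\emph{Step 3: an integral structure.} For $\gamma=(\tau,t)\in\Gamma_H$ put $c(\gamma)=t+\frac i2|\tau|^2$. Then
\[
c(\gamma\gamma')=c(\gamma)+c(\gamma')+i\langle\tau',\tau\rangle ,
\]
and $c(\gamma)\in\theta^{-1}\cO$ when $\tau$ is a root or $0$. So $i\langle\tau',\tau\rangle\in\theta^{-1}\cO$ for any two roots with $\re\langle\tau',\tau\rangle\ne0$. An irreducible root lattice is spanned by the roots not orthogonal to a given root. Therefore $i\langle\Lambda,\Lambda\rangle\subset\theta^{-1}\cO$ and $c(\Gamma_H)\subset\theta^{-1}\cO$.

Define $M=\cO\oplus i\theta\,\cO\Lambda\oplus i\theta\cO\subset\C\oplus V\oplus\C$. It is finitely generated and spans $\C^{n+1}$, and the form $\phi=i\langle\,,\rangle$ takes values in $\theta\cO$ on it. So $M$ is an $\cO$-lattice of rank $n+1$, and its stabilizer in $\PU(n,1)$ is arithmetic. By \eqref{transl}, $\Gamma_H$ preserves $M$. Thus $v_x=i\theta\hat x$ lies in $M$ for every full $x$.

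The module $M$ is generated by $v_0$, $e_\infty$, and the vectors $v_x$ with $x=(\tau,t_0)$ and $\tau$ a root. Lift $g$ to $\U(n,1)$ so that $gv_0=e_\infty$. Any other generator $v$ lies in $\mathcal V$ and has $|\langle v,v_0\rangle|=\lambda$. Hence $gv=\zeta v_{x'}$ for some full $x'$ and some $\zeta\in\C$. Then
\[
-\zeta\theta=\phi(gv,e_\infty)=\phi(v,v_0)\in\theta\cO ,
\]
so $\zeta\in\cO$. Thus $gM\subset M$, and equality holds because $|\det g|=1$. So $\Gamma'$ has finite index both in $\Gamma$ and in the stabilizer of $M$.
\end{proof}

\subsection{Hexagonal cusps}

The next result excludes a whole interval of values of $\lambda$.

\begin{prop}\label{hex}
Suppose that $r\le3$, $\Lambda$ is similar to $A_2^r$, $a=1/\sqrt3$, $F=\mu_6\wr S_r$ and $\lambda^2\le4.4$. Then $\lambda^2=3$.
\end{prop}

\begin{proof}
By \eqref{twist}, $\lambda^2\ge3$. The form $E$ is unimodular on $\Lambda$. Using \eqref{triple}, we can therefore choose the origin so that $(\tau,\frac12)\in\Gamma_H$ for all roots $\tau$.

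We first locate the full points. If $x=(z,s)$ is full, then \eqref{twist} gives $\|E(\tau,z)\|<\frac18$ for every root $\tau$. After a translation in $\Gamma_H$, we have $|E(\tau,z)|<\frac18$ for every root. Take three roots with sum zero in the $j$th coordinate line. The three values of $E(\cdot,z)$ have sum zero, and the sum of their squares is $2\sqrt3|z_j|^2$. So $2\sqrt3|z_j|^2\le\frac1{32}$, and $|z|^2<0.0271$.

Suppose that $x=(z,s)$ and $x'=(z',s')$ are two such points in different $\Gamma_H$-orbits. Then $|z-z'|^2<0.11$. Distinct full points have $\rho^2\ge1/4.4>0.227$, so $\|\im w(x,x')\|>0.47$. Choose a root $\tau$ with $\re\langle z-z',\tau\rangle\le0$, and let $x''=(\tau,\frac12)x$. Then $\re w(x'',x')<0.35$, and
\[
\im w(x'',x')=\im w(x,x')-\tfrac12-\tfrac12E(\tau,z+z')
\]
is within $0.16$ of an integer. A vertical translate of $x''$ then has $\rho^2<0.15$ from $x'$, a contradiction.

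So the full points form one $\Gamma_H$-orbit, and the stabilizer in $\Gamma_\infty$ of a full point $x$ maps onto $F$. Since $-1\in F$, we get $\sigma_x(\tau)=\sigma_x(-\tau)=-\sigma_x(\tau)$. Hence $\sigma_x=\frac12$ on roots. Move $x$ to $0$. Then $F<\Gamma$, and the points $(\tau,\pm\frac12)$ are full for all roots $\tau$.

Choose $g\in\Gamma$ with $g0=\infty$. The point $g\infty$ is full, so we may assume $g\infty=0$. Then
\[
g(\alpha,z,\beta)=(\beta/\lambda,\ Uz,\ \lambda\alpha),
\]
where $U\in\U(V)$ normalizes $F$ and $U^2\in F$. The map $U$ permutes the coordinate lines, which are the nontrivial eigenlines of the reflections of order $6$ in $F$. Multiplying $g$ by an element of $F$, we may assume that $U$ acts on the first line by a scalar $u$. Then $u^{12}=1$.

Put $\kappa=\sqrt3/\lambda$, so $0.68<\kappa^2\le1$, and let $\tau$ be a root in the first line. The point $(\tau,-\frac12)$ is represented by $(\bar\omega/\sqrt3,\tau,1)$. Its image under $g$ is $(\kappa u\omega\tau,\frac12\kappa^2)$, of weight $\lambda/\kappa$. Letting $\tau$ vary, we find points $(\kappa\zeta\tau,\frac12\kappa^2)$ of this weight for all $\zeta\in u\mu_6$. By \eqref{sep}, each of them either equals the full point $(\tau,\frac12)$ or has $\rho\ge\kappa^2/\sqrt3>0.39$ from it.

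Suppose $u\notin\mu_6$, and take $\zeta=e^{\pm\pi i/6}$. Then
\[
\re w=\frac{1+\kappa^2-\sqrt3\kappa}{2\sqrt3}\in(0,0.08),
\]
and for one choice of sign $|\im w|=\big|\frac{1-\kappa^2}2-\frac{\kappa}{2\sqrt3}\big|<0.29$. So $0<\rho<0.39$, which is impossible. Hence $u\in\mu_6$, and we take $\zeta=1$. Now
\[
\rho\le\frac{(1-\kappa)^2}{2\sqrt3}+\frac{1-\kappa^2}2<0.17 .
\]
So the two points coincide, and $\kappa=1$.
\end{proof}

\section{Large point groups and Theorem~\ref{A}}\label{final}

\subsection{Large point groups}

We use the classical list of finite primitive subgroups of $\mathrm{PGL}_r(\C)$ \cite{Bl}, \cite[\S8.5]{Fe}. For $r=2$ they are $\mathfrak A_4$, $S_4$ and $\mathfrak A_5$. For $r=3$ they have order $36$, $60$, $72$, $168$, $216$ or $360$. For $r=4$ they have order at most $11520$, except for $\mathrm{PSp}_4(3)$, of order $25920$.

\begin{lem}\label{point}
Let $F<\U(r)$ be a finite group preserving a lattice $\Lambda\subset V=\C^r$.
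\begin{enumerate}
\item Let $r=2$ and $|F|>48$. Then either $|F|=96$, $i\in F$ and $\Lambda\sim D_4$; or $|F|=72$, $\omega\in F$ and $\Lambda\sim D_4$; or $F=\mu_6\wr S_2$ and $\Lambda\sim A_2^2$.
\item Let $r=3$ and $|F|>432$. Then either $|F|=576$ and $\Lambda$ is a hermitian orthogonal sum of lattices similar to $D_4$ and $A_2$, the first being stable under $i$; or $|F|\in\{648,1296\}$, $\omega\in F$ and $\Lambda\sim A_2^3$, $E_6$ or $E_6^*$.
\item Let $r=4$ and $|F|>69120$. Then $|F|\le155520$, $\omega\in F$ and $\Lambda\sim E_8$.
\end{enumerate}
\end{lem}

\begin{proof}
The representation $V\oplus\bar V$ is defined over $\Q$. This has two consequences.

(a) An abelian subgroup acting through $t$ characters has order at most $6^t$. Its order is at most $2\cdot6^{t-1}$ unless each character takes values in $\mu_4$ or in $\mu_6$. Indeed, a character of order $j$ occurs together with its $\varphi(j)$ Galois conjugates, up to inversion. For $\varphi(j)=4,6,8$ we have $j\le12,18,30$.

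(b) If $F$ is irreducible, its character field $K$ is $\Q$ or imaginary quadratic. Its group $Z$ of scalars then has order at most $6$. Also $|\tr|^2$ is rational, which excludes the primitive groups of order $60$ and $360$ for $r\le3$.

(1) If $F$ is monomial, its diagonal subgroup has order above $24$, so it is $\mu_6^2$ by (a). For a reflection $f$ of order $6$, the map $1-f$ is a sixth root of unity times an orthogonal projection. So $\Lambda\sim A_2^2$ and $F=\mu_6\wr S_2$.

Let $F$ be primitive. If $F/Z=S_4$, some trace has norm $2$, so $K\ne\Q(\omega)$ and $|Z|=4$. In this case $[F,F]=\SL_2(3)$. If $F/Z=\mathfrak A_4$, then $|Z|=6$. An element of $F$ of projective order $3$ is $\pm\tr(f)$ times an element of $\SL_2(3)$ of trace $\pm1$, and this scalar is a root of unity in $K$. So again $\SL_2(3)\subset F$. Thus $\Lambda$ is a module of rank one over the Hurwitz order, and $\Lambda\sim D_4$.

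(2) If $F$ is monomial, (a) shows that it permutes the axes transitively. Its diagonal subgroup has order above $72$, and so has index at most $2$ in $\mu_6^3$. Hence $|F|\in\{648,1296\}$. If $F$ is primitive, then $|F/Z|$ is $168$ or $216$. In the first case $\sqrt{-7}\in K$ and $|F|\le336$. In the second case $3$ divides $|Z|$, and again $|F|\in\{648,1296\}$.

For these two orders, a Sylow $3$-subgroup is monomial of order $81$. By (a) it contains $\mu_3^3$ and permutes the axes cyclically. The intersections of $\Lambda$ with the axes span a lattice $\Lambda_0\sim A_2^3$, and $(1-\omega)\Lambda\subset\Lambda_0$. So $\Lambda/\Lambda_0$ is a cyclic code in $\mathbb F_3^3$ with no word of weight one. The zero, repetition and sum-zero codes give $A_2^3$, $E_6$ and $E_6^*$.

In the remaining case $V=V_2\oplus V_1$, with $V_2$ primitive of dimension $2$. The line $V_1$ is the fixed space of $[F,F]$, so $\Lambda\cap V_2$ is a lattice in $V_2$. By (1), $|F|=96\cdot6$, and $F$ contains a reflection of order $6$ fixing $V_2$. This splits $\Lambda$ as above.

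(3) Decompose $V$ into primitive blocks permuted by $F$, and apply (a) to the subgroup that is scalar on every block. For blocks of dimensions $(1,1,1,1)$, $(2,1,1)$ and $(3,1)$, we get $|F|\le6^4\cdot24$, $6^3\cdot120$ and $6^2\cdot360$ respectively. For dimensions $(2,2)$ we get $|F|\le6^2\cdot2\cdot24^2$, unless one block is icosahedral. In that case the other block is its Galois conjugate, and $|F|\le6^2\cdot120$. All these bounds are below $69120$, so $F$ is primitive.

By (b), $F/Z=\mathrm{PSp}_4(3)$ and $|Z|\ge3$. So $[F,F]=\Sp_4(3)$, $K=\Q(\omega)$ and $Z=\mu_6$. The group $\Sp_4(3)$ preserves the $\Z[\omega]$-lattice $E_8$. It has no nontrivial representation of degree less than $4$ in any characteristic, so it is irreducible on $E_8$ modulo every prime of $\Z[\omega]$. Every invariant $\Z[\omega]$-lattice is therefore a scalar multiple of $E_8$.
\end{proof}

\subsection{The proof of Theorem~\ref{A}}

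Let $2\le n\le5$, and let $\Gamma$ be a nonuniform lattice with $|\chi(\Gamma)|\le\nu(n)$. By Theorem~\ref{B} it suffices to show that $\Gamma$ is arithmetic. Proposition~\ref{volume} gives
\begin{equation}\label{main}
\lambda^n\Pf<\delta_n|F|,\qquad(\delta_2,\delta_3,\delta_4,\delta_5)=(0.732,\ 0.0873,\ 0.0143,\ 0.000143).
\end{equation}
The Hermite constants in dimensions $2,4,6,8$ \cite[Ch.~1]{CS} give
\begin{equation}\label{hermite}
\Pf\ge\sqrt3\,a,\quad2a^2,\quad\sqrt3\,a^3,\quad a^4\qquad(n=2,3,4,5),
\end{equation}
with equality exactly for $A_2$, $D_4$, $E_6$ and $E_8$. By \eqref{twist}, $a\ge\sqrt3$ if $\lambda=1$, and $a\ge1$ if $\lambda^2=2$. In all other cases $\lambda^2>2.618$.

If $\omega\Lambda=\Lambda$, then $q=\sqrt3\,a$ is a value of $E$, and so is an integer. For $A_2^r$, $D_4$, $E_6$, $E_6^*$ and $E_8$, the Pfaffian is then $q^r$, $2q^2/3$, $q^3/3$, $3q^3/8$ and $q^4/9$ respectively. Its integrality forces $3\mid q$ for $D_4$, $E_6$ and $E_8$, and $2\mid q$ for $E_6^*$. If $\Lambda\sim D_4$ and $i\Lambda=\Lambda$, then $2a$ and $2a^2$ are integers, so $a$ is an integer.

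Below, (i)--(iv) are the cases of Proposition~\ref{criterion}.

\medskip\noindent\emph{The case $n=2$.}
By \eqref{twist} and \eqref{hermite}, $\Pf\ge3$ if $\lambda=1$, and $\Pf\ge2$ if $\lambda^2<3$. So $\lambda^2\Pf\ge3>4\delta_2$. Thus $|F|=6$, $\Lambda\sim A_2$ and $\lambda^2q<4.4$. Lemma~\ref{small} excludes $q=2$ and $q=4$. If $q=3$, then $\lambda=1$ and we are in case (i). If $q=1$, then Proposition~\ref{hex} puts us in case (iii).

\medskip\noindent\emph{The case $n=3$.}
Here $\Pf\ge6$ if $\lambda=1$, and $\Pf\ge2$ if $\lambda^2=2$. So $\lambda^3\Pf>4.23>48\delta_3$, and Lemma~\ref{point}(1) applies.

If $|F|=96$, then $2a^2\lambda^3<8.39$ with $a$ an integer. So $(\lambda^2,a)$ is $(2,1)$ or $(1,2)$, which is case (ii) or (iv). If $|F|=72$, then $\lambda^3\Pf<6.29$. For $\Lambda\sim D_4$ this forces $q=3$ and $\lambda=1$, which is case (i). For $\Lambda\sim A_2^2$ it forces $q\le2$, and Lemma~\ref{small} excludes $q=2$. So $q=1$ and $\lambda^2<3.5$, and Proposition~\ref{hex} gives case (iii).

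\medskip\noindent\emph{The case $n=4$.}
Here $\Pf\ge9$ if $\lambda=1$, and $\Pf\ge2$ if $\lambda^2=2$. So $\lambda^4\Pf>6.85>432\delta_4$, and Lemma~\ref{point}(2) applies.

Suppose $|F|=576$. Then $\lambda^4\Pf<8.24$, and $\Pf$ is even because of the summand $D_4$. So $\lambda^2=2$ and $\Pf=2$. The hexagonal summand then has Pfaffian $1$ and minimum $1/\sqrt3$, contradicting $a\ge1$.

Otherwise $\lambda^4\Pf<1296\,\delta_4<18.54$. If $\Lambda\sim E_6$, then $q=3$ and $\lambda=1$, which is case (i). If $\Lambda\sim E_6^*$, then $q=2$ and $\Pf=3$, and Lemma~\ref{small} gives the contradiction $\lambda^4\Pf>20$. If $\Lambda\sim A_2^3$, then $q\le2$, and Lemma~\ref{small} again excludes $q=2$. So $q=1$ and $\lambda^2\ge3$. For $|F|=648$ we have $\lambda^4<9.27$, so $\lambda^2=3$. For $|F|=1296$ we have $F=\mu_6\wr S_3$ and $\lambda^2<4.31$, so $\lambda^2=3$ by Proposition~\ref{hex}. Either way we are in case (iii).

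\medskip\noindent\emph{The case $n=5$.}
Suppose $|F|\le69120$. Then $\lambda^5\Pf<10$, so $\lambda^2\le2$. If $\lambda=1$, then $9\le a^4\le\Pf\le9$. If $\lambda^2=2$, then $1\le a^4\le\Pf\le1$. In both cases equality holds in \eqref{hermite}, so $\Lambda\sim E_8$ and we are in case (i) or (ii).

If $|F|>69120$, then Lemma~\ref{point}(3) gives $\Lambda\sim E_8$, $3\mid q$ and $\lambda^5\Pf<22.3$. So $q=3$ and $\lambda=1$, which is case (i).

\medskip
In every case $\Gamma$ is arithmetic by Proposition~\ref{criterion}, and Theorem~\ref{A} follows. \qed

\end{document}
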